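\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{quest}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\N}{\mathrm N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\title{On Artin's primitive root problem for polynomials,\\ tori and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a monic integer polynomial of degree $n$. Are there infinitely many primes $p$ such that $f$ is irreducible modulo $p$ and its roots generate $\F_{p^n}^*$? For $n\geq 3$ no such polynomial was known, even under the generalized Riemann hypothesis. We prove that in every degree almost all polynomials have this property, on a set of primes of positive upper density. We also prove Artin's conjecture for subgroups of large rank in a product $G$ of an abelian variety and a torus: if a finitely generated group of rational points contains $32(\dim G)^3$ independent points, then the primes modulo which it generates $G$ form a set which is finite or has positive natural density. The analytic input is the zero-free half-plane for Dedekind zeta functions established in recent preprints.
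\end{abstract}

\section{Introduction}

Artin's problem asks how often a fixed global element generates a group of points over the residue field. We study it for groups of dimension greater than one. A monic integer polynomial of degree $n$ is called \emph{primitive modulo $p$} if it is irreducible modulo $p$ and its roots have order $p^n-1$ in $\F_{p^n}^*$. Equivalently, the non-zero linear recurrences over $\F_p$ with this characteristic polynomial have period $p^n-1$.

\begin{quest}\label{qpoly}
Is a given monic polynomial $f\in\Z[X]$ primitive modulo infinitely many primes?
\end{quest}

There are necessary conditions: for instance, $f$ must be irreducible modulo some prime, and $f(0)\neq\pm1$. If $\alpha$ is a root of $f$, the question concerns the point $\alpha$ of the $n$-dimensional torus $\Res_{\Q(\alpha)/\Q}\Gm$, at the primes which are inert in $\Q(\alpha)$. So it belongs with the following one.

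\begin{quest}\label{qgroup}
Let $G=A\times T$, where $A$ is an abelian variety and $T$ is a torus over a number field $K$, and let $\Gamma\subseteq G(K)$ be finitely generated and Zariski dense. Do the primes $\p$ for which $\Gamma$ maps onto $G(k_\p)$ have a natural density? Is it positive as soon as there are infinitely many such primes?
\end{quest}

We give a positive answer to Question~\ref{qpoly} for almost all polynomials of each degree, and to Question~\ref{qgroup} for every $G$ and every $\Gamma$ containing sufficiently many independent points.

Here is how these results compare with earlier work. We write GRH for the Riemann hypothesis for all Dedekind zeta functions.

\begin{itemize}
\item In degree $1$, Question~\ref{qpoly} is Artin's conjecture. Hooley \cite{Hooley} proved it under GRH, and Lenstra \cite{Lenstra} extended this to finitely generated subgroups of $\Gm$ over global fields. Without GRH, Gupta and Murty \cite{GM84} and Heath-Brown \cite{HB86} showed that exceptions are rare. A recent preprint \cite{OpenAI} obtains infinitely many primes for every admissible base.

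\item In degree $2$ the problem was solved under GRH by Roskam \cite{Roskam02}. Kimmel \cite{Kimmel} treats, also under GRH, primes of residue degree $2$ in certain larger fields. Cohen \cite{Cohen} has unconditional results on elements of almost maximal order in quadratic fields.

\item The problem in higher degree was raised by Roskam \cite{Roskam01}. It has remained open under GRH, see the last section of \cite{Jarviniemi}, and to our knowledge no polynomial of degree at least $3$ was known to be primitive modulo infinitely many primes. We prove in Theorem~\ref{thmpoly} that, for every $n$, almost all $f$ of degree $n$ are primitive modulo a set of primes whose upper density is positive and is within $\varepsilon$ of the predicted value. For example, for all but finitely many primes $q$, the polynomial $X^3+X+q$ is primitive modulo infinitely many primes.

\item For elliptic curves, Question~\ref{qgroup} goes back to Lang and Trotter \cite{LT}. Under GRH, Gupta and Murty \cite{GM86} obtained the density for subgroups of rank at least $18$ on curves over $\Q$ without complex multiplication; see also \cite{AGM}, and \cite{HV} for function fields. We know of no such result for a simple abelian variety of dimension at least $2$. (The generalization studied by Virdol \cite{Virdol} bounds the number of cyclic factors of the cokernel.) In Theorem~\ref{thmgroup} we answer Question~\ref{qgroup} when $\Gamma$ contains $32g^3$ independent points, where $g=\dim G$. Under GRH it suffices to have $8g^3-2g+1$ of them, that is, $7$ for an elliptic curve. As a consequence, the Mordell--Weil group of any abelian variety over a suitable number field maps onto the group of points over the residue field for $99\%$ of the primes, see Corollary~\ref{corMW}.

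\item What stops Hooley's method in dimension $g>1$ is that $G(k_\p)$ has about $(\N\p)^g$ elements, whereas the height argument of Matthews \cite{Matthews} bounds the size of the reduction of $\Gamma$ from below by a power of $\N\p$ with exponent less than $1$, however large the rank. Theorem~\ref{thmsize} gives an exponent which tends to $g$ as the number of independent points grows.
\end{itemize}

The proof of Theorem~\ref{thmsize} combines a zero estimate with a determinant which is divisible by many primes at once. Such determinants underlie the larger sieve of Gallagher \cite{Gallagher} and the method of Bombieri--Pila, Heath-Brown and Salberger \cite{BP,HB02,Salberger}; see also Walsh \cite{Walsh}. The division of the prime factors of the index into ranges is Hooley's. The idea of playing many bases against each other, which takes us from large rank to a single polynomial, comes from \cite{GM84,HB86}.

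Two limitations should be stated. First, we do not answer Question~\ref{qpoly} for any polynomial of degree at least $3$ named in advance: as in \cite{GM84,HB86}, the proof does not locate the possible exceptions. Second, Theorems~\ref{thmgroup} and~\ref{thmpoly} and Corollary~\ref{corMW} rely on Theorem~\ref{qrh}, which we quote from a preprint. Any common zero-free half-plane would do, so they can also be read as consequences of GRH, and they are new in that form too. Theorem~\ref{thmsize} needs no information on zeros of zeta functions.

\section{Preliminaries}

Throughout, $G=A\times T$ is as in Question~\ref{qgroup}, has dimension $g\geq1$ and is written additively, and $\Gamma$ is a finitely generated subgroup of $G(K)$. The letter $\ell$ denotes a prime number. We write $\cG_K$ for the absolute Galois group of $K$ and $\mu$ for its Haar measure of mass $1$.

Points $P_1,\dots,P_s$ of $G(K)$ are \emph{independent} if the multiples of $(P_1,\dots,P_s)$ are Zariski dense in $G^s$. In this case they are linearly independent over $\Z$ modulo any algebraic subgroup $H\neq G$, because for $(a_i)\neq0$ the condition $\sum a_iX_i\in H$ defines a proper algebraic subgroup of $G^s$. On an abelian variety with geometric endomorphism ring $\Z$, independence is just linear independence. On a split torus it means that all the coordinates are multiplicatively independent.

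Fix a finite set $S$ of prime numbers, containing those which ramify in $K$, away from which $A$ and $T$ have good reduction and the points of $\Gamma$ are integral. We only consider primes $\p$ of $K$ not above $S$. We denote by $k_\p$ the residue field, by $\sigma_\p\in\cG_K$ a Frobenius element, by $\Gamma_\p$ the image of $\Gamma$ in $G(k_\p)$, and by $i_\Gamma(\p)$ the index of $\Gamma_\p$. We have $\#G(k_\p)\ll(\N\p)^g$.

For $m\geq1$ let $\Gamma^{1/m}=\{Q\in G(\bar K): mQ\in\Gamma\}$. The field $K(\Gamma^{1/m})$ is finite and Galois over $K$, and unramified away from $S$ and $m$. For $\sigma\in\cG_K$ put
$$C_m(\sigma)=G[m]\big/(\sigma-1)\Gamma^{1/m}.$$
The order of this group is a locally constant class function of $\sigma$.

\begin{lem}\label{cokernel}
If $\p\nmid m$, then $G(k_\p)/(\Gamma_\p+mG(k_\p))\simeq C_m(\sigma_\p)$. In particular, for $\p\nmid\ell$ and $e\geq0$, we have $v_\ell(i_\Gamma(\p))=e$ if and only if $C_{\ell^{e+1}}(\sigma_\p)$ has order $\ell^e$.
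\end{lem}
\begin{proof}
Reduction identifies $G[m]$ with the $m$-torsion of $G(\bar k_\p)$, and $\sigma_\p$ with the Frobenius map $\varphi$. Both $m$ and $\varphi-1$ are surjective on $G(\bar k_\p)$, the latter by Lang's theorem. The snake lemma gives an isomorphism from $G(k_\p)/mG(k_\p)$ to $G[m]/(\varphi-1)G[m]$ which sends $mQ$ to $(\varphi-1)Q$. This proves the first assertion. For the second, note that the order of a finite abelian group $B$ has $\ell$-adic valuation $e$ exactly when $B/\ell^{e+1}B$ has order $\ell^e$.
\end{proof}

If $\sigma,\tau\in\cG_K$ and $\tau$ fixes $G[m]$, then
\begin{equation}\label{cocycle}
(\tau\sigma-1)Q=(\sigma-1)Q+(\tau-1)Q\qquad\text{for }Q\in\Gamma^{1/m},
\end{equation}
and $(\tau-1)Q$ depends only on $\tau$ and $mQ$. Let $\cH\subseteq\cG_K$ be the subgroup fixing all torsion points of $G$, and let $V=\varprojlim G[m]=\prod_\ell V_\ell$ be the Tate module. The elements $(\tau-1)Q$ define the Kummer homomorphism $\kappa:\cH\to\Hom(\Gamma,V)$. The following result builds on work of Ribet \cite{Ribet}.

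\begin{thm}[{\cite[Theorem 1]{Bertrand}, see also \cite[Proposition A.9]{BHP}}]\label{kummer}
If $P_1,\dots,P_s\in\Gamma$ are independent, then the image of $\cH$ under $\tau\mapsto(\kappa(\tau)(P_i))_i$ is open in $V^s$.
\end{thm}

We call $\ell$ \emph{generic} for $P_1,\dots,P_s$ if this image maps onto $G[\ell]^s$. By Theorem~\ref{kummer}, all but finitely many primes are generic.

\begin{thm}[{\cite[Main theorem]{Liu}}]\label{qrh}
The Dedekind zeta function of a number field has no zero of real part greater than $7/8$.
\end{thm}

As reported in \cite{Liu}, this was first obtained for arbitrary number fields by Cureton and Thorner, with $31/32$ in place of $7/8$. From now on, $\theta\in[1/2,1)$ is any number such that no Dedekind zeta function has a zero of real part greater than $\theta$. Thus we may take $\theta=7/8$, and $\theta=1/2$ under GRH. Zeros of zeta functions enter only through the next lemma.

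\begin{lem}\label{fixed}
Let $\Omega$ be a non-empty finite set on which $\cG_K$ acts with $w$ orbits, the action being unramified away from $S$ and $\ell$. For $x\geq2$ we have
$$\sum_{\N\p\leq x,\ \p\nmid\ell}\#\Omega^{\sigma_\p}\ll w\,\frac{x}{\log x}+\#\Omega\cdot x^\theta\log(\ell\,\#\Omega),$$
with an implied constant depending only on $K$, $S$ and $\theta$.
\end{lem}
\begin{proof}
We may suppose that $w=1$. Then $\Omega$ is the set of $K$-embeddings of a field $L$, and the sum is at most the number of primes of $L$ of norm at most $x$. Let $n_L=[K:\Q]\,\#\Omega$ be the degree of $L$ and $d_L$ the absolute value of its discriminant. By \cite[Proposition $4'$]{Serre} we have
$$\log d_L\leq n_L\sum_{p\in S\cup\{\ell\}}(\log p+\log n_L)\ll\#\Omega\log(\ell\,\#\Omega).$$
Fix a smooth function $\phi\geq0$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, with Mellin transform $\tilde\phi$. For $u\geq4$ the explicit formula reads
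$$\sum_{\PP}\sum_{j\geq1}\log(\N\PP)\,\phi\big((\N\PP)^j/u\big)=u\,\tilde\phi(1)-\sum_\rho u^\rho\tilde\phi(\rho),$$
where $\PP$ runs over the primes of $L$ and $\rho$ over all zeros of $\zeta_L$, with multiplicity. The trivial zeros contribute $O(n_L)$. The number of non-trivial zeros with $|\operatorname{Im}\rho-t|\leq1$ is $O(\log d_L+n_L\log(|t|+2))$ by \cite[Lemma 5.4]{LO}, and $\tilde\phi$ decays rapidly in vertical strips. So these zeros contribute $O(u^\theta(\log d_L+n_L))$. Hence $L$ has
$$\ll u/\log u+u^\theta(\log d_L+n_L)$$
primes of norm in $(u,2u]$. It has $O(n_L)$ primes of norm at most $8$, and we conclude by summing over dyadic intervals.
\end{proof}

By Lemma~\ref{cokernel}, for $\p\nmid\ell$ the index $i_\Gamma(\p)$ is divisible by $\ell$ exactly when some non-zero linear form $G[\ell]\to\F_\ell$ vanishes on $(\sigma_\p-1)\Gamma^{1/\ell}$. We now count the primes for which this happens.

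\begin{lem}\label{forms}
Suppose that $\Gamma$ is generated by independent points $P_1,\dots,P_s$ and that $\ell$ is generic for them. Let $\Lambda$ be a non-empty set of non-zero linear forms on $G[\ell]$, stable under $\F_\ell^*$ and under $\cG_K$, with $w$ orbits under $\cG_K$. The number of primes $\p$ of norm at most $x$ such that $\p\mid\ell$, or such that some element of $\Lambda$ vanishes on $(\sigma_\p-1)\Gamma^{1/\ell}$, is
$$\ll\frac{w}{\ell^{s+1}}\cdot\frac{x}{\log x}+\frac{\#\Lambda}{\ell}\,x^\theta\log\ell .$$
The implied constant does not depend on $\ell$, $\Lambda$ or $x$.
\end{lem}
\begin{proof}
The group $\Gamma$ is free of rank $s$, so $M=\Gamma^{1/\ell}/\Gamma$ is an $\F_\ell$-vector space containing $G[\ell]$ with codimension $s$. A basis of the quotient is given by points $Q_i$ with $\ell Q_i=P_i$. Let $\Omega$ be the set of linear forms on $M$ whose restriction to $G[\ell]$ lies in $\Lambda$. Then $\#\Omega=\ell^s\#\Lambda\leq\ell^{s+2g}$.

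Consider an element of $\Omega$ with restriction $\lambda$. Composing it with $\tau\in\cH$ preserves $\lambda$ and adds $\lambda((\tau-1)Q_i)$ to the value at $Q_i$. Since $\ell$ is generic and $\lambda\neq0$, the group $\cH$ is transitive on each fibre of $\Omega\to\Lambda$. So $\Omega$ has $w$ orbits.

If $\lambda\in\Lambda$ vanishes on $(\sigma_\p-1)\Gamma^{1/\ell}$, then $\sigma_\p$ fixes every extension to $M$ of every non-zero multiple of $\lambda$. This gives $(\ell-1)\ell^s$ fixed points in $\Omega$, and we apply Lemma~\ref{fixed}. The primes above $\ell$ are absorbed by the second term, because $\#\Lambda\geq\ell-1$.
\end{proof}

\section{An application of the zero estimates on group varieties}

\begin{thm}\label{thmsize}
Suppose that $\Gamma$ contains $s\geq1$ independent points. Then for $y\geq1$ we have
$$\sum_{\p\,:\ \#\Gamma_\p\leq y}\log\N\p\ll y^{1/g+2/s}.$$
In particular, if $\eta>2g^2/(s+2g)$, then $i_\Gamma(\p)\leq x^\eta$ for all but $o(x/\log x)$ primes of norm at most $x$.
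\end{thm}

The exponent in the first assertion cannot be less than $1/g$, because the sum includes all primes with $\#G(k_\p)\leq y$. The corresponding exponent in \cite{Matthews} is $1+2/s$.

Passing to a finite extension of $K$ does not change $\#\Gamma_\p$ and does not decrease the sum. So in this section we suppose that $T=\Gm^t$, and we embed $G$ in a projective space $\mathbb P^m$ over $K$ by a very ample line bundle on $A\times(\mathbb P^1)^t$. Let $h$ be the absolute logarithmic Weil height on $\mathbb P^m$. Let $r(D)$ be the dimension of the space of forms of degree $D$ modulo those which vanish on $G$. We have $r(D)\asymp D^g$ for $D\geq1$.

We use the zero estimate of Masser and W\"ustholz \cite{MW}, in the following form, which is the case without multiplicities of \cite[Th\'eor\`eme 2.1]{Philippon}. There is a constant $c$, depending only on the embedded group $G$, with this property. Let $E\subset G(\mathbb C)$ be a finite set containing $0$. If a form of degree $D$ vanishes on all sums of $g$ elements of $E$ but not on $G$, then there is a connected algebraic subgroup $H\neq G$ such that $E$ meets at most $cD^g$ cosets of $H$.

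\begin{lem}\label{determinant}
Let $\Gamma$ be as in Theorem~\ref{thmsize}, let $D\geq1$, and put $r=r(D)$. There are monomials $M_1,\dots,M_r$ of degree $D$ and points $Q_1,\dots,Q_r\in\Gamma$, with coordinate vectors $\mathbf q_1,\dots,\mathbf q_r\in K^{m+1}$, such that
$$\det\big(M_i(\mathbf q_j)\big)\neq0\qquad\text{and}\qquad h(Q_j)\ll D^{2g/s}.$$
\end{lem}
\begin{proof}
Let $P_1,\dots,P_s\in\Gamma$ be independent. Put $R=\lceil(cD^g)^{1/s}\rceil$, and let $E$ consist of the points $\sum a_iP_i$ with $0\leq a_i\leq R$. These points are distinct modulo every algebraic subgroup $H\neq G$, and there are $(R+1)^s>cD^g$ of them. By the zero estimate, a form of degree $D$ which vanishes on all sums of $g$ elements of $E$ vanishes on $G$.

Choose monomials $M_1,\dots,M_r$ which are a basis of the forms of degree $D$ modulo those vanishing on $G$. The matrix of their values at these sums has rank $r$, so it has a non-zero minor of size $r$. Finally, up to a bounded error, $h$ is the sum of a N\'eron--Tate height on $A$ and of multiples of the heights of the coordinates on $\Gm^t$. So the points in question have height $O(R^2)$.
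\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmsize}]
Let $D\geq1$ be minimal such that $r=r(D)\geq2y$. Then $D\ll y^{1/g}$ and $r\ll y$. Let $\Delta\neq0$ be the determinant of Lemma~\ref{determinant}. Normalize the absolute values of $K$ so that the product formula holds and a uniformizer at $\p$ has absolute value $1/\N\p$. For each place $v$ put
$$\lambda_v=-\log|\Delta|_v+D\sum_{j=1}^r\log\|\mathbf q_j\|_v ,$$
where $\|\cdot\|_v$ is the maximum norm. This number does not change if we rescale the $\mathbf q_j$. By the product formula,
$$\sum_v\lambda_v=[K:\Q]\,D\sum_{j=1}^r h(Q_j)\ll r\,y^{1/g+2/s}.$$
Expanding the determinant shows that $\lambda_v\geq0$ at the finite places, and that the sum of the $\lambda_v$ over the infinite places is at least $-[K:\Q]\log r!$.

Discard the finitely many primes at which the embedding of $G$ does not extend to the integral model. Let $\p$ be any other prime with $\#\Gamma_\p\leq y$, and rescale so that $\|\mathbf q_j\|_\p=1$ for all $j$. Points with the same reduction give columns which are proportional modulo $\p$. So the matrix $(M_i(\mathbf q_j))$ has rank at most $y$ modulo $\p$, and at least $r-y$ of its elementary divisors at $\p$ are non-units. Therefore $\lambda_\p\geq(r/2)\log\N\p$. Summing over these primes we get
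$$\frac r2\sum_\p\log\N\p\ll r\,y^{1/g+2/s}+r\log r,$$
which proves the first assertion.

For the second we may suppose that $\eta<g$. If $\N\p\leq x$ and $i_\Gamma(\p)>x^\eta$, then $\#\Gamma_\p\ll x^{g-\eta}$. The number of such primes is therefore $O(x^{(g-\eta)(1/g+2/s)})$. The hypothesis on $\eta$ says precisely that this exponent is less than $1$.
\end{proof}

\section{An extension of a result by Gupta and Murty}

In this section we answer Question~\ref{qgroup} for subgroups of large rank, and we allow any prescribed index $t\geq1$. For each $\ell$ put $e=v_\ell(t)$ and
$$E_\ell=\{\sigma\in\cG_K:\ \#C_{\ell^{e+1}}(\sigma)=\ell^e\}.$$
These sets are open, closed and stable under conjugation. Let $\delta_z$ be the measure of $\bigcap_{\ell\leq z}E_\ell$. By Lemma~\ref{cokernel} and the Chebotarev density theorem, $\delta_z$ is the density of the primes $\p$ such that $v_\ell(i_\Gamma(\p))=v_\ell(t)$ for all $\ell\leq z$. The limit $\delta$ of the non-increasing numbers $\delta_z$ is the density predicted by Artin's heuristic.

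\begin{thm}\label{thmgroup}
Suppose that $\Gamma$ contains $s$ independent points, where
$$s>\frac{4g^3}{1-\theta}-2g.$$
Then the set of primes $\p$ with $i_\Gamma(\p)=t$ has natural density $\delta$. Moreover, there is a number $z_0$ such that $\delta>0$ if $\delta_{z_0}>0$, while the set is finite if $\delta_{z_0}=0$.
\end{thm}

For the next two lemmas we keep this hypothesis, and we fix independent points $P_1,\dots,P_s$ in $\Gamma$. Since $\theta\geq1/2$, we have $s>6g\geq2g+2$.

\begin{lem}\label{tail}
The primes $\p$ for which $i_\Gamma(\p)$ has a prime factor greater than $z$ have upper density $O(1/z)$ as $z\to\infty$.
\end{lem}
\begin{proof}
Replacing $\Gamma$ by a subgroup replaces the index by a multiple, so we may suppose that $\Gamma$ is generated by $P_1,\dots,P_s$. Take $z$ so large that all $\ell>z$ are generic. The hypothesis on $s$ allows us to choose $\eta$ with
$$\frac{2g^2}{s+2g}<\eta<\frac{1-\theta}{2g}.$$
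By Theorem~\ref{thmsize}, the index has a prime factor greater than $x^\eta$ for only $o(x/\log x)$ primes of norm at most $x$. For $z<\ell\leq x^\eta$ we apply Lemma~\ref{forms} to the set of all non-zero linear forms, for which $w\leq\#\Lambda<\ell^{2g}$. The number of primes of norm at most $x$ whose index is divisible by such an $\ell$ is
$$\ll\sum_{z<\ell\leq x^\eta}\Big(\ell^{2g-s-1}\frac{x}{\log x}+\ell^{2g-1}x^\theta\log\ell\Big)\ll\frac{x}{z\log x}+x^{\theta+2g\eta}\log x .$$
The last term is $o(x/\log x)$ because $\theta+2g\eta<1$.
\end{proof}

\begin{lem}\label{positive}
Let $z\geq1$, and suppose that every prime $\ell>z$ is generic and does not divide $t$. Then
$$\delta\geq\delta_z\prod_{\ell>z}(1-\ell^{2g-s}).$$
\end{lem}
\begin{proof}
Fix $\sigma\in\cG_K$ and choose $\tau\in\cH$ at random for the Haar measure. By \eqref{cocycle}, whether $\tau\sigma$ lies in $E_\ell$ depends only on the component of $\kappa(\tau)$ in $\Hom(\Gamma,V_\ell)$. The image of $\kappa$ is an abelian profinite group, so it is the product of its pro-$\ell$ parts. Hence the events $\tau\sigma\in E_\ell$ are independent as $\ell$ varies.

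Let $\ell>z$, and choose $Q_i$ with $\ell Q_i=P_i$. If $\tau\sigma\notin E_\ell$, then some non-zero linear form on $G[\ell]$ vanishes at all the points $(\tau\sigma-1)Q_i$. By \eqref{cocycle}, and because $\ell$ is generic, the tuple of these points is uniformly distributed in $G[\ell]^s$. So the probability that $\tau\sigma\notin E_\ell$ is at most $\ell^{2g-s}$. The lemma follows by integrating over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgroup}]
Let $z\geq t$. We have $i_\Gamma(\p)=t$ if and only if $v_\ell(i_\Gamma(\p))=v_\ell(t)$ for all $\ell\leq z$ and the index has no prime factor greater than $z$. By Lemma~\ref{tail}, the upper and the lower density of our set are both $\delta_z+O(1/z)$. Hence both are equal to $\delta$.

Take $z_0\geq t$ such that all $\ell>z_0$ are generic. If $\delta_{z_0}>0$, then $\delta>0$ by Lemma~\ref{positive}. If $\delta_{z_0}=0$, then the open set $\bigcap_{\ell\leq z_0}E_\ell$ is empty. In that case Lemma~\ref{cokernel} shows that a prime of index $t$ must divide some $\ell\leq z_0$.
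\end{proof}

\begin{cor}\label{corMW}
Let $A$ be a non-zero abelian variety over a number field $K$, and let $\varepsilon>0$. There is a finite extension $L$ of $K$ such that the reduction map $A(L)\to A(k_\PP)$ is surjective for a set of primes $\PP$ of $L$ of natural density at least $1-\varepsilon$.
\end{cor}
\begin{proof}
Choose $s$ as in Theorem~\ref{thmgroup}, so large that $\prod_\ell(1-\ell^{2g-s})\geq1-\varepsilon$. Each simple factor of $A$ has infinite rank over $\bar K$ by \cite{FJ}. So, after enlarging $K$, there are $s$ independent points $P_i\in A(K)$. By Theorem~\ref{kummer}, their Kummer image contains $cV^s$ for some integer $c\geq1$.

Choose points $P_i'$ with $cP_i'=P_i$, and let $L$ be the field which they generate over $K$. They are independent. An element $\tau\in\cH$ fixes $L$ exactly when all the $\kappa(\tau)(P_i)$ lie in $cV$, and then $\kappa(\tau)(P_i)=c\,\kappa(\tau)(P_i')$. So the Kummer image of the $P_i'$ over $L$ is all of $V^s$, and every prime is generic for them. Now apply Theorem~\ref{thmgroup} and Lemma~\ref{positive} to $\Gamma=A(L)$, with $t=z=1$.
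\end{proof}

\section{On a problem by Roskam}

Let $f\in\Z[X]$ be monic and irreducible of degree $n$, with $f(0)\neq0$. Let $I(f)$ be the set of primes $p\nmid f(0)$ modulo which $f$ is irreducible. For $p\in I(f)$, let $i_f(p)$ be the index in $\F_{p^n}^*$ of the subgroup generated by a root of $f$. It does not depend on the root, and $f$ is primitive modulo $p$ exactly when $i_f(p)=1$.

Let $\alpha$ be a root of $f$ in $\bar\Q$, put $T=\Res_{\Q(\alpha)/\Q}\Gm$, and let $\Gamma\subseteq T(\Q)$ be generated by $\alpha$. Over $\bar\Q$ we have $T=\Gm^n$, and the coordinates of the point $\alpha$ are the roots of $f$. Up to finitely many exceptions, $I(f)$ consists of the primes whose Frobenius permutes the roots as an $n$-cycle, and for these primes $i_f(p)=i_\Gamma(p)$. By Lemma~\ref{cokernel} and the Chebotarev density theorem, the primes $p\in I(f)$ such that $i_f(p)$ has no prime factor $\ell\leq z$ have a density $\delta_z(f)$. Let $\delta(f)$ be its limit as $z\to\infty$, and let $\bar d(f)$ be the upper density of the primes modulo which $f$ is primitive. Clearly $\bar d(f)\leq\delta(f)$, and Artin's heuristic predicts equality.

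We say that a prime $q$ is \emph{simple for $f$} if $v_q(f(0))=1$ and $q\nmid\disc f$. We put $c_n=e^{-4n^2}/(8n)$.

\begin{thm}\label{thmpoly}
Let $n\geq1$ and $0<\varepsilon\leq c_n$. There is a finite set $\Sigma$ of primes, depending only on $n$ and $\varepsilon$, with the following property. If $f\in\Z[X]$ is monic of degree $n$, is irreducible modulo at least one prime, and has a simple prime outside $\Sigma$, then
$$\bar d(f)\geq\delta(f)-\varepsilon\geq c_n .$$
In particular $f$ is primitive modulo infinitely many primes. Among the monic polynomials of degree $n$ with coefficients in $[-H,H]$, the proportion satisfying these hypotheses tends to $1$ as $H\to\infty$.
\end{thm}

For an odd prime $q$, the polynomial $X^3+X+q$ is irreducible and has discriminant $-4-27q^2$. Its Galois group contains a $3$-cycle and $q$ is simple for it. This gives the example in the introduction.

We will use two elementary facts. The first concerns $T[\ell]\simeq\F_\ell^n$. An element $\sigma\in\cG_\Q$ acts on it by permuting the coordinates and multiplying by $\chi_\ell(\sigma)$, where $\chi_\ell$ is the cyclotomic character modulo $\ell$. Suppose that $\sigma$ acts on the roots as an $n$-cycle. Then the coordinates of a $\sigma$-invariant linear form, read along the cycle, are a geometric progression with ratio $\chi_\ell(\sigma)^{\pm1}$. So $T[\ell]/(\sigma-1)T[\ell]$ has order $\ell$ if $\chi_\ell(\sigma)^n=1$, and is trivial otherwise.

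The second concerns a simple prime $q$. The roots of $f$ are distinct modulo any prime $\mathfrak q$ above $q$ of a Galois number field containing them. So exactly one root has non-zero valuation at $\mathfrak q$, and this valuation is the ramification index of $\mathfrak q$ over $q$. Since $f$ is irreducible, every root arises in this way for some $\mathfrak q$.

\begin{lem}\label{deficit}
Let $f_1,\dots,f_M\in\Z[X]$ be monic and irreducible of degree $n$, and suppose that their $nM$ roots are multiplicatively independent. Then
$$\sum_{j=1}^M\big(\delta(f_j)-\bar d(f_j)\big)\leq\frac{8n^3}{(1-\theta)^2}.$$
\end{lem}
\begin{proof}
Put $\eta=(1-\theta)/2$ and $s=\lceil2n^2/\eta\rceil$. The implied constants below may depend on the polynomials.

We first deal with the prime factors of the index up to $x^\eta$. Let $f$ be one of the $f_j$. The point $\alpha$ of $T$ is independent. Take $z$ so large that every $\ell>z$ is generic for it, and let
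$$\Lambda=\{\lambda\in\F_\ell^n:\ \lambda_1^n=\dots=\lambda_n^n\neq0\},$$
viewed as a set of linear forms on $T[\ell]$. It is stable under $\F_\ell^*$ and $\cG_\Q$, and it has at most $n^{n-1}(\ell-1)$ elements. The subgroup of $\cG_\Q$ fixing the roots acts through a subgroup of $\F_\ell^*$ of index at most $n!$, so $\Lambda$ has at most $n!\,n^{n-1}$ orbits. If $p\in I(f)$, then a non-zero linear form which vanishes on $(\sigma_p-1)\Gamma^{1/\ell}$ is $\sigma_p$-invariant, hence lies in $\Lambda$. By Lemma~\ref{forms}, applied to the single point $\alpha$, the number of $p\leq x$ in $I(f)$ such that $i_f(p)$ has a prime factor in $(z,x^\eta]$ is
\begin{equation}\label{middle}
\ll\sum_{z<\ell\leq x^\eta}\Big(\frac{x}{\ell^2\log x}+x^\theta\log\ell\Big)\ll\frac{x}{z\log x}+x^{\theta+\eta}.
\end{equation}

For the larger prime factors we treat the polynomials together. Let $J\subseteq\{1,\dots,M\}$ have $s$ elements. We claim that
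\begin{equation}\label{gcd}
\gcd_{j\in J}\,i_{f_j}(p)\leq x^\eta
\end{equation}
for all but $o(x/\log x)$ of the primes $p\leq x$ in $\bigcap_{j\in J}I(f_j)$.

Let $L$ be the splitting field of $\prod_{j\in J}f_j$. It suffices to consider the primes $p$ which lie below an unramified prime $\PP$ of $L$ with a given Frobenius $\sigma\in\Gal(L/\Q)$. This $\sigma$ acts as an $n$-cycle on the roots of each $f_j$ with $j\in J$, so it has order $n$. Let $K$ be its fixed field, and consider the torus $T'=\Res_{L/K}\Gm$, which has dimension $n$ over $K$. Choose a root $\alpha_j$ of $f_j$ for each $j\in J$, and let $\Gamma'\subseteq T'(K)=L^*$ be the group which these roots generate. Over $\bar K$, the coordinates of $\alpha_j$ are all the roots of $f_j$. So the $\alpha_j$ are $s$ independent points of $T'$.

The prime $\p$ of $K$ below $\PP$ has norm $p$ and is inert in $L$. Thus, for all but finitely many $p$, we have $T'(k_\p)=k_\PP^*\simeq\F_{p^n}^*$. This group is cyclic, so $i_{\Gamma'}(\p)$ is the left-hand side of \eqref{gcd}. As $\eta>2n^2/(s+2n)$, the claim follows from Theorem~\ref{thmsize}.

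There are finitely many sets $J$. Hence, for all but $o(x/\log x)$ primes $p\leq x$, each prime $\ell>x^\eta$ divides $i_{f_j}(p)$ for at most $s-1$ of the indices $j$ with $p\in I(f_j)$. All the numbers $i_{f_j}(p)$ divide $p^n-1$, which has at most $n/\eta$ prime factors greater than $x^\eta$. So the number of $j$ such that $p\in I(f_j)$ and $i_{f_j}(p)$ has a prime factor greater than $x^\eta$ is at most
$$B=\frac{(s-1)n}{\eta}\leq\frac{2n^3}{\eta^2}=\frac{8n^3}{(1-\theta)^2}.$$

Let $\pi_j(x)$ be the number of $p\leq x$ modulo which $f_j$ is primitive. Combining this bound with \eqref{middle}, in which $\theta+\eta<1$, we obtain
$$\sum_{j=1}^M\bar d(f_j)\geq\limsup_{x\to\infty}\frac1{\pi(x)}\sum_{j=1}^M\pi_j(x)\geq\sum_{j=1}^M\delta_z(f_j)-B-O(1/z).$$
It remains to let $z$ tend to infinity.
\end{proof}

\begin{lem}\label{uniform}
Let $f\in\Z[X]$ be monic of degree $n$ and irreducible modulo some prime. If $f$ has a simple prime $q>\lceil n/(2c_n)\rceil$, then $\delta(f)\geq2c_n$.
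\end{lem}
\begin{proof}
Put $z=\lceil n/(2c_n)\rceil$, and let $m$ be either a prime or the product of all primes up to $z$. Let $F$ be the field generated by the roots of $f$ and the $m$-th roots of unity. The splitting field of $f$ is unramified at $q$, so the ramification index of $q$ in $F$ is $q-1$ if $m=q$, and is $1$ otherwise. In both cases it is coprime to $m$. The valuations above $q$ then show that, for each $\ell\mid m$, the roots of $f$ are independent modulo $\ell$-th powers in $F$. By Kummer theory, if $Q\in T(\bar\Q)$ satisfies $mQ=\alpha$, then $\tau\mapsto(\tau-1)Q$ maps $\cG_F$ onto $T[m]$.

Let $U\subseteq\cG_\Q$ be the set of elements which act on the roots as an $n$-cycle. Fix $\sigma\in U$ and choose $\tau\in\cG_F$ at random. By \eqref{cocycle}, the point $(\tau\sigma-1)Q$ is uniformly distributed in $T[m]$. The group $C_m(\tau\sigma)$ is the quotient of $T[m]/(\sigma-1)T[m]$ by the subgroup which this point generates. So it is trivial with probability
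$$\prod_{\ell\mid m,\ \chi_\ell(\sigma)^n=1}\Big(1-\frac1\ell\Big).$$

We have $\chi_\ell(\sigma)^n=1$ on a set of measure at most $n/(\ell-1)$. Taking $m=\ell$, we see that the primes $p\in I(f)$ with $\ell\mid i_f(p)$ have density at most $n/(\ell(\ell-1))$. Summing over $\ell>z$ gives
$$\delta(f)\geq\delta_z(f)-n/z\geq\delta_z(f)-2c_n .$$
Now take for $m$ the product of the primes up to $z$. Since $1-1/\ell\geq e^{-2/\ell}$, we get
$$\delta_z(f)\geq\int_Ue^{-2W(\sigma)}\,d\mu(\sigma),\qquad\text{where}\quad W(\sigma)=\sum_{\ell\leq z,\ \chi_\ell(\sigma)^n=1}\frac1\ell .$$
The integral of $W$ over $\cG_\Q$ is at most $\sum_\ell n/(\ell(\ell-1))\leq n$. So $W\leq2n^2$ outside a set of measure at most $1/(2n)$. The Galois group of $f$ contains an $n$-cycle, whose centralizer has order $n$, so $\mu(U)\geq1/n$. Therefore $\delta_z(f)\geq e^{-4n^2}/(2n)=4c_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpoly}]
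Call a monic irreducible polynomial $f$ of degree $n$ with $f(0)\neq0$ \emph{exceptional} if $\bar d(f)<\delta(f)-\varepsilon$. By Lemma~\ref{deficit}, a family of exceptional polynomials whose roots are multiplicatively independent has at most $8n^3/((1-\theta)^2\varepsilon)$ members. Choose such a family $f_1,\dots,f_M$, possibly empty, with $M$ maximal. Let $\Sigma$ consist of the prime factors of $f_1(0)\cdots f_M(0)$ and the primes up to $\lceil n/(2c_n)\rceil$.

Let $f$ satisfy the hypotheses, with a simple prime $q\notin\Sigma$. The roots of the $f_j$ are units at all primes above $q$. Each root of $f$ is the only one with non-zero valuation at some prime above $q$. So the roots of $f,f_1,\dots,f_M$ are multiplicatively independent. By the maximality of $M$, the polynomial $f$ is not exceptional. Together with Lemma~\ref{uniform}, this gives $\bar d(f)\geq\delta(f)-\varepsilon\geq c_n$.

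We finally count the polynomials. Modulo any prime, a proportion at least $1/(2n)$ of the monic polynomials of degree $n$ are irreducible. A prime $q$ is simple for $f$ exactly when $v_q(f(0))=1$ and $f/X$ is squarefree and prime to $X$ modulo $q$. This is a condition modulo $q^2$, satisfied by a proportion at least $(q-1)(q-2)/q^3$ of the residue classes. Both proportions have a divergent sum over the primes outside $\Sigma$. By the Chinese remainder theorem, applied to larger and larger finite sets of primes, each of the two hypotheses fails only on a set of polynomials of density zero.
\end{proof}

\end{document}
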